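\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\BPS}{\mathcal{BPS}}
\newcommand{\pH}{{}^{p}\mathcal{H}}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\HP}{HP}
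\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}

\title[Framed DT theory of the $3$-torus]{Framed Donaldson--Thomas theory and Langlands duality for local systems on the $3$-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every connected reductive group $G$ we determine the Donaldson--Thomas complex of $G$-local systems on the $3$-torus as a dg module over the algebra of tautological classes. It is formal, and it is an explicit sum over Levi subgroups. We deduce that the framed complexified instanton Floer homology of the $3$-torus is the rational homology of $\Hom(\Z^3\times\SU(2),K)$, where $K\subset G$ is a maximal compact subgroup. We then show that neither the dg module nor the framed Floer homology changes when $G$ is replaced by its Langlands dual.
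\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected complex reductive group. A $G$-local system on the $3$-torus, framed at a base point, is a triple of commuting elements of $G$. We write $\Loc^{\mathrm f}_G$ for the scheme of such triples, $\Loc_G=\Loc^{\mathrm f}_G/G$ for the quotient stack, and $\pi_G\colon\Loc_G\to X_G$ for its good moduli space. A nondegenerate invariant symmetric form on $\g$ and the torsion orientation of \cite{NS} determine the \emph{Donaldson--Thomas (DT) sheaf} $\varphi_G$ on $\Loc_G$ \cite{BBBJ}. It gives two invariants,
\[
M_G=R\Gamma(\Loc_G,\varphi_G),\qquad \HP^i_\#(G)=\HH^{i+\dim G}(\Loc^{\mathrm f}_G,\varphi_G).
\]
The cohomology of the first is the cohomological DT invariant of $T^3$. The second is the \emph{framed complexified instanton Floer homology} of $T^3$, which goes back to \cite{AM} for $\SL_2$. Coefficients are rational throughout.

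Kaubrys \cite{Kau24} computed the graded vector space $\HH^*(M_G)$ for $\GL_n$, for $\SL_n$, and for $\PGL_n$ with $n$ prime. He deduced that $\SL_n$ and $\PGL_n$ give the same answer when $n$ is prime. His results do not determine $\HP_\#(G)$, and he left its computation open. The missing information is the action of the cochains of $\B G$ on $M_G$. Our aim is to compute $M_G$ for every $G$, together with the cochain-level action of all tautological classes, and to prove Langlands duality in this stronger form.

\subsection{Background on cohomological integrality}
For a Levi subgroup $L\subset G$, let $Z_L$ be the identity component of its centre, and put $d_L=\dim Z_L$ and $W_L=N_G(L)/L$. Since \cite{Kau24}, cohomological integrality has been proved for all $G$ in \cite{BDIKP}, and for all $3$-manifolds in \cite{HK}. It expresses $\pi_{G*}\varphi_G$ in terms of perverse sheaves $\BPS_L$ on the spaces $X_L$; see Theorem \ref{thm:dec}. The general theorem does not identify these sheaves, and it does not describe the action of $\HH^*(\B G)$.

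\subsection{Tautological classes and cohomological integrality}
Let $\T_G$ be the free graded-commutative algebra on the positive degree K\"unneth components of the characteristic classes of the universal local system (Definition \ref{def:taut}). It contains $\HH^*(\B G)$, and $M_G$ is a dg module over it. For a torus $Z$ we have $\T_Z=\HH^*(Z^3\times\B Z)$.

A \emph{parameter} for $L$ is a homomorphism $\rho=(s_1,s_2,s_3,\psi)\colon\Z^3\times\SL_2\to L$ with $s_i$ semisimple and $\psi$ algebraic. It is \emph{discrete} if its centraliser has identity component $Z_L$. Let $\mathcal D(L)$ be the finite set of discrete parameters modulo conjugation and modulo multiplication of the $s_i$ by elements of $Z_L$. Put $B(L)=\Q[\mathcal D(L)]$.

\begin{thm}[Integrality over $\T_G$ = Theorem \ref{thm:A}]\label{intro:A}
For every connected reductive group $G$ there is an isomorphism in the derived category of dg $\T_G$-modules
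\[
M_G\cong\bigoplus_{L}\bigl(B(L)\otimes\T_{Z_L}\bigr)^{W_L}[2d_L].
\]
The sum is over conjugacy classes of Levi subgroups. The right side has zero differential, and $\T_G$ acts on it through the restriction maps $\T_G\to\T_{Z_L}$.
\end{thm}

Forgetting the module structure recovers the formulas of \cite{Kau24} for $\HH^*(M_G)$. The proof is by induction on the semisimple rank. For semisimple $G$, Hall induction accounts for the proper Levi subgroups and leaves a single extension class. We show that the $\Ext^1$ group containing this class vanishes.

\subsection{Framed Floer homology}
Taking the derived fibre over $\HH^*(\B G)$ answers the question left open in \cite{Kau24}.

\begin{thm}[Framed Floer homology = Theorem \ref{thm:B}]\label{intro:B}
Let $K\subset G$ be a maximal compact subgroup. For every $i\in\Z$,
\[
\HP^{-i}_\#(G)\cong\HH_i\bigl(\Hom(\Z^3\times\SU(2),K),\Q\bigr).
\]
\end{thm}

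\subsection{Langlands duality}
Let $G^\vee$ be the Langlands dual of $G$. A Weyl-invariant inner product on the rational cocharacters identifies $\HH^*(\B G)$ with $\HH^*(\B G^\vee)$, and hence $\T_G$ with $\T_{G^\vee}$.

\begin{thm}[Langlands duality = Theorem \ref{thm:C}]\label{intro:C}
For every connected reductive group $G$, the dg modules $M_G$ and $M_{G^\vee}$ over $\T_G\cong\T_{G^\vee}$ are quasi-isomorphic. In particular $\HP^i_\#(G)\cong\HP^i_\#(G^\vee)$ for all $i$.
\end{thm}

Here is the case of $\SL_2$ and $\PGL_2$. For $K=\SU(2)$, the space in Theorem \ref{intro:B} consists of $\Hom(\Z^3,\SU(2))$ and eight copies of $\SO(3)$. For $K=\SO(3)$, it consists of the identity component of $\Hom(\Z^3,\SO(3))$, seven copies of $\SO(3)/(\Z/2)^2$ and one copy of $\SO(3)$. In both cases
\[
\sum_i\dim\HP_\#^{-i}\,t^i=(1+3t^2+3t^3+t^5)+8(1+t^3)=9+3t^2+11t^3+t^5 .
\]

The isomorphism $M_G\cong M_{G^\vee}$ depends on choices, and we do not prove that it can be made equivariant for the mapping class group. With integer coefficients no such isomorphism exists in general (Remark \ref{rem:Z}).

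\subsection{Relation to skein modules}
By Theorem \ref{intro:B}, $\dim\HP^0_\#(G)$ is the number of connected components of $\Hom(\Z^3\times\SU(2),K)$. For $\SL_n$ this is $\sum_{\lambda\vdash n}\gcd(\lambda)^3$, which agrees with the dimension of the generic skein module of $T^3$ found in \cite{GJV}. Gunningham and Safronov \cite{GS} relate completed generic skein modules to DT sheaves for all $3$-manifolds, and for $\SL_2$ they identify the completed skein module with $\HP^0_\#$. Pei \cite{Pei} predicts skein dimensions for $T^3$ by a different sum over nilpotent orbits. We use none of these results.

\subsection{Relation to the work of Hennecart--Kinjo and Henningson--Wyllard}
According to \cite{Dav26}, forthcoming work of Hennecart and Kinjo proves the duality of the graded vector spaces $\HH^*(M_G)$ for many more pairs of groups. We claim no priority for that consequence of Theorem \ref{intro:C}. Our contributions are the dg module, the framed theory, and duality for both.

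Several ingredients come from elsewhere. Exponential charts were introduced into this problem in \cite{Kau24}, and general reductions from the multiplicative to the additive setting are proved in \cite{Kau25,Kin}. We give a direct version which keeps track of $W_L$. Kac and Smilga \cite{KS} argued that bound states in supersymmetric matrix mechanics correspond to distinguished nilpotent orbits. The equalities of dimensions in Section \ref{sec:dual} were found by Henningson and Wyllard \cite{HW1,HW2} in their count of bound states of $\mathcal N=4$ Yang--Mills theory on $T^3$. We include proofs, because we need these equalities equivariantly for outer automorphisms. The topological half of Theorem \ref{intro:B} adapts an argument of Baird \cite{Bai}.

\section{Preliminaries}

\subsection{Conventions}
Functors on sheaves are derived, and Tate twists are ignored. Sums over $L$ run over conjugacy classes of Levi subgroups. Points of $X_G$ are conjugacy classes $[s]$ of commuting triples of semisimple elements. We write $H_s$ for the centraliser of $s$ and $\h_s$ for its Lie algebra. An open substack is \emph{saturated} if it is pulled back from the good moduli space.

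For a reductive Lie algebra $\h=\z(\h)\oplus\h_{\mathrm{ss}}$, let $C_k(\h)\subset\h^k$ be the scheme of commuting $k$-tuples. Let $\Dist(\h)$ be the set of distinguished nilpotent orbits. Equivalently, it is the set of conjugacy classes of homomorphisms $\mathfrak{sl}_2\to\h$ with centraliser $\z(\h)$ \cite{CM}.

\subsection{The tautological algebra}

\begin{defn}[Tautological algebra]\label{def:taut}
Let $p$ run through homogeneous polynomial generators of $\HH^*(\B G)$, and let $a$ run through a homogeneous basis of $\HH_*(T^3)$. Then $\T_G$ is the free graded-commutative algebra on those symbols $p/a$ whose degree $\deg p-\deg a$ is positive.
\end{defn}

For a connected graded-commutative algebra $A$, maps $\T_G\to A$ are the same as maps $\HH^*(\B G)\to\HH^*(T^3)\otimes A$ which send $\HH^{>0}$ into $\HH^*(T^3)\otimes A^{>0}$. Thus $\T_G$ depends functorially on the algebra $\HH^*(\B G)$. Flat bundles have no rational characteristic classes of positive degree, so the universal local system defines a map $\T_G\to\HH^*(\Loc_G)$. This is an isomorphism when $G$ is a torus.

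Since $\T_G$ is free, a map from it to a rational $E_\infty$-algebra is specified, uniquely up to homotopy, by its effect on cohomology. We obtain $\T_G\to R\Gamma(\Loc_G,\Q)$. This makes $M_G$ an object of the derived category $D(\T_G)$ of dg modules.

The classes $p/[\mathrm{pt}]$ generate a copy of $\HH^*(\B G)$ in $\T_G$. For a $G$-variety $Y$ and a bounded constructible complex $\mathcal F$ on $Y/G$ there is the Eilenberg--Moore isomorphism
\begin{equation}\label{eq:EM}
R\Gamma(Y,\mathcal F)\cong\Q\otimes^{\mathbb L}_{\HH^*(\B G)}R\Gamma(Y/G,\mathcal F).
\end{equation}
Indeed, $G$ is connected, so the direct image of $\mathcal F$ on $\B G$ is a finite iterated extension of shifted constant sheaves.

\subsection{Hall induction and BPS sheaves}
Let $P$ be a parabolic subgroup with Levi factor $L$. In the correspondence
\[
\Loc_L\xleftarrow{\ q\ }\Loc_P\xrightarrow{\ p\ }\Loc_G
\]
the map $p$ is proper. We fix a spin structure on $T^3$. Then \cite[Theorem B]{KPS} and the orientations constructed there give a morphism
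\begin{equation}\label{eq:KPS}
q^*\varphi_L\longrightarrow p^!\varphi_G .
\end{equation}
It induces the \emph{Hall induction} map $\theta_{L*}\pi_{L*}\varphi_L\to\pi_{G*}\varphi_G$, where $\theta_L\colon X_L\to X_G$ is the natural finite map. We identify $\HH^*(\B Z_L)$ with the subalgebra of $\HH^*(\B L)$ generated by the Chern classes of characters of $L$.

\begin{thm}[{\cite[Theorem 9.3.3]{BDIKP}, \cite[Theorem 5.1]{HK}}]\label{thm:dec}
The complex $\pi_{L*}\varphi_L$ lies in perverse degrees $\geq d_L$. Put $\BPS_L=\pH^{d_L}\pi_{L*}\varphi_L$, so that cup product gives a map
\begin{equation}\label{eq:iota}
\BPS_L\otimes\HH^*(\B Z_L)[-d_L]\longrightarrow\pi_{L*}\varphi_L .
\end{equation}
There are $W_L$-equivariant structures on the sheaves $\BPS_L$ such that \eqref{eq:iota}, followed by Hall induction, gives an isomorphism
\[
\bigoplus_L\bigl(\theta_{L*}\BPS_L\otimes\HH^*(\B Z_L)[-d_L]\bigr)^{W_L}\xrightarrow{\ \sim\ }\pi_{G*}\varphi_G .
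\]
The same holds for the stacks $C_3(\g)/G$, with the sheaves of vanishing cycles of $([x_1,x_2],x_3)$ on $\g^3/G$.
\end{thm}

The formulation in terms of Levi subgroups is given in \cite[\S1]{HK}. Any sign twist is absorbed into the equivariant structure. We assume nothing about this structure and determine it in Proposition \ref{prop:BPS}.

\section{BPS sheaves for commuting triples in a Lie algebra}

\begin{prop}[Additive BPS sheaves]\label{prop:add}
Let $H$ be connected and semisimple, and let $\beta$ be a nondegenerate invariant form on $\h$. The BPS sheaf of $C_3(\h)/H$ for the function $\beta([x_1,x_2],x_3)$ is a skyscraper at the origin with stalk $\Q[\Dist(\h)]$. The identification is natural for isomorphisms of $(\h,\beta)$. It is also compatible with rescaling $x_3$ on the simple factors of $\h$, so it does not depend on $\beta$.
\end{prop}

\begin{proof}
The stack $C_3(\h)/H$ is the $(-1)$-shifted cotangent stack of the $0$-shifted symplectic stack $C_2(\h)/H$. By the support lemma \cite[Theorem 7.2.15]{BDIKP}, its BPS sheaf is supported on the zero section $x_3=0$. The function is invariant under cyclic permutations of the $x_i$, so the BPS sheaf is a skyscraper at the origin. Call its stalk $V$. It follows that for each Levi subgroup $L\subset H$ the BPS sheaf is a constant sheaf on $\z(\mathfrak l)^3$, shifted by $[3d_L]$.

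Push the decomposition of Theorem \ref{thm:dec} forward to $C_2(\h)/\!\!/H$ and take the costalk at the origin. The summand for $L$ lands in degrees $\geq-3d_L+4d_L+d_L=2d_L$. So the degree zero part is $V$. On the other hand, by dimensional reduction \cite[Theorem A.1]{Dav17}, the direct image of the vanishing cycle sheaf on $C_2(\h)/H$ is the dualising complex. Therefore
\[
V=\HH_0^{\mathrm{BM}}(C_2^{\mathrm{nil}}/H),
\]
where $C_2^{\mathrm{nil}}$ is the variety of commuting pairs of nilpotent elements. This identification has the stated compatibilities.

The nilpotent elements in the centraliser of a nilpotent element $x_1$ form an irreducible variety. Its codimension in the centraliser is the rank of the reductive part of the centraliser. Hence $\dim C_2^{\mathrm{nil}}=\dim H$, and the components of this dimension are indexed by $\Dist(\h)$; compare \cite{Pre}. Their fundamental classes form a basis of $V$.
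\end{proof}

\section{Exponential charts and BPS sheaves for the \texorpdfstring{$3$}{3}-torus}

Fix a commuting semisimple triple $s$ in $G$. Put $H=H_s$, $\h=\h_s$ and $\z=\z(\h)$. Write points of $\h^3$ as $(\xi,x)$ with $\xi\in\z^3$ and $x\in\h_{\mathrm{ss}}^3$. Let $\m$ be the ideal of $\z^3\times\{0\}$. Let $I$ be the ideal of $C_3(\h)$; it is generated by the coordinates of the $[x_i,x_j]$.

\subsection{Exponential charts and d-critical structures}

\begin{lem}\label{lem:exp}
The map $\varepsilon_s(y_1,y_2,y_3)=(s_1e^{y_1},s_2e^{y_2},s_3e^{y_3})$ identifies a saturated analytic neighbourhood of $0$ in $C_3(\h)/H$ with one of $s$ in $\Loc_G$.
\end{lem}

\begin{proof}
Let $t$ be a semisimple element of a possibly disconnected reductive group $J$, with centraliser $J_t$. By Luna's slice theorem, $y\mapsto te^y$ identifies saturated neighbourhoods of $0\in\operatorname{Lie}(J_t)/J_t$ and of $t\in J/J$. It therefore also identifies the stacks of objects of these neighbourhoods equipped with commuting automorphisms or infinitesimal automorphisms. Apply this to $s_1\in G$, then to $s_2\in G_{s_1}$, and then to $s_3\in G_{s_1,s_2}$.
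\end{proof}

\begin{defn}[Adapted charts]
An \emph{adapted chart} at $s$ is a map $\varepsilon_s\circ a$ with two properties. First, $a$ is an $H$-equivariant automorphism of the germ of $C_3(\h)$ at $0$ which is the identity modulo $\m^2$. Second, the d-critical structure pulled back from $\Loc_G$ is defined by a function $\beta_\xi([x_1,x_2],x_3)$, where $\beta_\xi$ is a holomorphic family of nondegenerate invariant forms on $\h_{\mathrm{ss}}$.
\end{defn}

\begin{lem}\label{lem:adapted}
Adapted charts exist, and any two at $s$ are joined by a path of adapted charts.
\end{lem}

\begin{proof}
We work on small saturated Stein neighbourhoods and use averaging to make all choices $H$-invariant. The d-critical structure pulled back by $\varepsilon_s$ is represented, modulo $I^2$, by a function $f$ on a neighbourhood of $0\in\h^3$ which vanishes on $C_3(\h)_{\mathrm{red}}$. The embedding $C_3(\h)\subset\h^3$ is an isomorphism on tangent spaces at $0$. By \cite[Proposition 2.7]{Joy}, the partial derivatives of $f$ therefore generate $I$.

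Let $f_k$ be the part of $f$ of degree $k$ in $x$. The ideal $I$ is homogeneous, so the $x$-derivatives of each $f_k$ lie in $I$. By Euler's formula, $f_k=0$ for $k\leq2$, and
\[
f_3\in\m I,\qquad f-f_3\in\m^2I .
\]
The $\xi$-derivatives of $f$ and the $x$-derivatives of $f-f_3$ lie in $\m I$. By Nakayama's lemma, the $x$-derivatives of $F_t=f_3+t(f-f_3)$ generate $I$ for all $t\in[0,1]$.

The quadrics in $I$ have no term which is quadratic in a single $x_i$. So $f_3$ is trilinear, and differentiating in $x_3$ shows that $f_3=\beta_\xi([x_1,x_2],x_3)$. The form $\beta_\xi$ is invariant. It is nondegenerate because the derivatives of $f_3$ generate $I$.

Now use Moser's method. Solve $v_t(F_t)=f_3-f$ for a vector field $v_t$ in the $x$-directions with coefficients in $\m^2$. Its time one flow $a$ satisfies $f\circ a=f_3$ and is the identity modulo $\m^2$. It preserves $I$, which is the Jacobian ideal of both functions. This proves existence.

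Two adapted charts differ by an automorphism which is the identity modulo $\m^2$. Since $I^2\subset\m^4$, they have the same $\beta_\xi$. Conjugate this automorphism by $(\xi,x)\mapsto(\xi,tx)$. Because $f_3$ is homogeneous, the result preserves the d-critical structure, and it tends to the identity as $t\to0$.
\end{proof}

\subsection{Exponential charts and volume forms}
The orientation of $\Loc_G$ is the trivial line bundle, whose square is identified with the canonical bundle by the torsion volume form. An adapted chart has its own orientation, namely the canonical bundle $(\det\h)^{-2}$ of $\h^3/H$. The invariant form on $\g$ is nondegenerate on $\h$, so it trivialises this line bundle $H$-equivariantly.

We thus have two trivialisations of the canonical bundle of $\Loc_G$ on the chart. Their ratio is an invertible $H$-invariant function $r$. By construction \cite{BBBJ}, $\varphi_G$ is the vanishing cycle sheaf of the chart twisted by the torsor of square roots of $r$.

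\begin{lem}\label{lem:r}
The value $r(s)$ depends only on $[s]$. It takes finitely many values as $[s]$ runs through $X_G$.
\end{lem}

\begin{proof}
The fibre of the canonical bundle at $s$ is the determinant of the cohomology of the cotangent complex, which is dual to $\HH^*(T^3,\operatorname{ad}s)=\HH^*(T^3)\otimes\h$. The chart is minimal at $s$ and has the same derivative there as $\varepsilon_s$. So its trivialisation of this fibre is the one defined by Poincar\'e duality and the form on $\h$.

It follows that, up to a constant depending only on dimensions, $r(s)^{\pm1}$ is the Reidemeister torsion of the acyclic local system $\g/\h$. This local system is a sum of nontrivial characters $\chi$ of $\Z^3$ whose product is trivial. Since $T^2$ has Euler characteristic zero, the product formula shows that the torsion of $\chi$ is $\pm\chi(\lambda)$, where $\lambda\in\Z^3$ depends only on the Euler structure. So the torsion of $\g/\h$ is $\pm1$.
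\end{proof}

We choose once and for all a square root of each value $r(s)$. This trivialises the torsor on every small adapted chart.

\subsection{BPS sheaves for Levi subgroups}
Let $X_G^d\subset X_G$ be the set of $[s]$ such that $\z(\h_s)$ has dimension $d$ and is fixed pointwise by $H_s$. In a chart at one of its points, $X_G^d$ is the locus $\z^3\times\{0\}$, and the centraliser is constant along it. So the spaces $\Q[\Dist(\h_s)]^{H_s}$ form a local system $\mathcal L_d$ on $X_G^d$.

\begin{prop}\label{prop:local}
Near any point $[s]$, the complex $\pi_{G*}\varphi_G$ lies in perverse degrees $\geq\dim\z(\h_s)$. In a neighbourhood of $X_G^d$, the sheaf $\pH^d\pi_{G*}\varphi_G$ is the extension by zero of $\mathcal L_d[3d]$.
\end{prop}

\begin{proof}
Work in an adapted chart at $s$, and put $d=\dim\z$. Rescaling $x_3$ makes $\beta_\xi$ constant. The group $H^\circ$ is isogenous to the product of a semisimple group and a $d$-dimensional torus which acts trivially. The torus and the factor $\z^3$ contribute $\Q_{\z^3}[3d]\otimes\HH^*(\B\mathbb G_m^d)[-d]$ to the direct image. Passing from $H^\circ$ to $H$ takes invariants under a finite group. Theorem \ref{thm:dec} and Proposition \ref{prop:add} now give the first claim, and they give the second claim on each chart.

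It remains to see that these identifications agree on overlaps. An adapted chart at $s$ with $[s]\in X_G^d$ restricts to an adapted chart at each nearby point $se^\xi$. By Lemma \ref{lem:r}, $r$ is constant along $\z^3\times\{0\}$, so the chosen square roots match. Conjugation by $G$ takes adapted charts to adapted charts, and it respects the identifications by the naturality in Proposition \ref{prop:add}. Finally, two adapted charts at the same point give the same identification, by Lemma \ref{lem:adapted} and homotopy invariance.
\end{proof}

Put $Y_L=X_L^{d_L}$. A parameter $(s,\psi)$ for $L$ is discrete exactly when $[s]\in Y_L$ and $\psi$ is distinguished in the centraliser of $s$ in $\mathfrak l$. So the conjugacy classes of discrete parameters form a finite covering $\nu\colon\widetilde Y_L\to Y_L$ with $\nu_*\Q=\mathcal L_{d_L}$.

\begin{prop}[BPS sheaves for Levi subgroups]\label{prop:BPS}
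The variety $Y_L$ is closed in $X_L$ and is a finite disjoint union of $Z_L^3$-orbits with finite stabilisers. There is an isomorphism
\[
\BPS_L\cong\nu_*\Q[3d_L]
\]
which takes the equivariant structure of Theorem \ref{thm:dec} to the one given by the action of $W_L$ on $\widetilde Y_L$.
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:local} to the group $L$. It gives $\BPS_L\cong\nu_*\Q[3d_L]$ without the equivariance. In particular $Y_L$ is the support of $\BPS_L$, so it is a closed subvariety. It is smooth of dimension $3d_L$, and $Z_L^3$ acts on it with finite stabilisers. This proves the first claim.

From now on centralisers are taken in $G$. For $[s]\in Y_L$, the algebra $\h_s\cap\mathfrak l$ is a Levi subalgebra of $\h_s$ with centre $\z(\mathfrak l)$. Hence
\begin{equation}\label{eq:centre}
\z(\h_s)\subset\z(\mathfrak l),\quad\text{with equality if and only if }\h_s\subset\mathfrak l .
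\end{equation}
Equality holds for generic $Z_L^3$-translates of $s$. Two points of $Y_L$ at which equality holds are $G$-conjugate only through $N_G(L)$. Since $W_L$ acts faithfully on $Z_L$, it acts freely on a dense open set $Y_L^\circ$ of such points, and $H_s\subset L$ on this set. Thus $\theta_L$ embeds $Y_L^\circ/W_L$ as an open subset of $X_G^{d_L}$.

By \eqref{eq:centre}, only the summand $(\theta_{L*}\BPS_L)^{W_L}$ of Theorem \ref{thm:dec} contributes to $\pH^{d_L}\pi_{G*}\varphi_G$ on this subset. Proposition \ref{prop:local}, applied to $G$, identifies it there with $\mathcal L_{d_L}[3d_L]$. Pulling back gives the required equivariant isomorphism over $Y_L^\circ$. An isomorphism of local systems on a dense Zariski open subset of a smooth variety extends uniquely, so it extends to $Y_L$.
\end{proof}

\section{Cohomological integrality over the tautological algebra}

\subsection{Formulating integrality for dg modules}
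Put
\[
N_L=\HH^*(X_L,\BPS_L)\otimes\HH^*(\B Z_L)[-d_L].
\]
The isogeny $Z_L\to L/[L,L]$ identifies $\T_{Z_L}$ with $\T_{L/[L,L]}$, which acts on $N_L$ by cup product. We regard $N_L$ as a dg $\T_L$-module with zero differential through $\T_L\to\T_{Z_L}$.

The components of $\widetilde Y_L$ are indexed by $\mathcal D(L)$, and each is a quotient of $Z_L^3$ by a finite subgroup. So Proposition \ref{prop:BPS} gives an isomorphism of $W_L$-equivariant $\T_{Z_L}$-modules
\begin{equation}\label{eq:N}
N_L\cong B(L)\otimes\T_{Z_L}[2d_L].
\end{equation}
Let $\iota_L\colon N_L\to\HH^*(M_L)$ be the map of graded vector spaces induced by \eqref{eq:iota}.

\begin{thm}[Integrality over $\T_G$]\label{thm:A}
Let $G$ be connected and reductive.
\begin{enumerate}
\item The map $\iota_G$ is induced by a morphism $N_G\to M_G$ in $D(\T_G)$.
\item There is an isomorphism $M_G\cong\bigoplus_L(B(L)\otimes\T_{Z_L})^{W_L}[2d_L]$ in $D(\T_G)$.
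\end{enumerate}
\end{thm}

There are three steps. We first check that Hall induction is linear over $\T_G$. We then prove the vanishing of an $\Ext^1$ group. Finally, we use this vanishing to split off $B(G)$ by induction.

\subsection{Step 1: Linearity}

\begin{lem}\label{lem:ind}
Hall induction $M_L\to M_G$ is a morphism in $D(\T_G)$.
\end{lem}

\begin{proof}
By \eqref{eq:KPS} it is the composite
\[
M_L\to R\Gamma(\Loc_P,q^*\varphi_L)\to R\Gamma(\Loc_P,p^!\varphi_G)\to M_G .
\]
The three maps are linear over the cochains of $\Loc_L$, $\Loc_P$ and $\Loc_G$ respectively. Since $\B P\to\B L$ is a homotopy equivalence, the two resulting maps $\T_G\to R\Gamma(\Loc_P,\Q)$ agree on cohomology. They are therefore homotopic.
\end{proof}

\begin{lem}\label{lem:killed}
If $G$ is semisimple, the image of $\iota_G$ is annihilated by $\HH^{>0}(\Loc_G)$.
\end{lem}

\begin{proof}
The set $Y_G$ is finite. The image of the map
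\[
\HH^*_{Y_G}(X_G,\pi_{G*}\varphi_G)\longrightarrow\HH^*(M_G)
\]
is an $\HH^*(\Loc_G)$-submodule. We compute it on the summands of Theorem \ref{thm:dec}.

For $L\neq G$, the sheaf $\BPS_L$ is a shifted local system on a smooth affine variety of dimension $3d_L>0$. Its cohomology with supports in the finite set $\theta_L^{-1}(Y_G)$ lies in degree $3d_L$, while its global cohomology lies in degrees $\leq0$. So the map vanishes on these summands. The image is therefore $\iota_G(B(G))$. It is concentrated in degree zero, and the lemma follows.
\end{proof}

\subsection{Step 2: Vanishing of extensions}

\begin{lem}\label{lem:ext}
For every Levi subgroup $L\subset G$ and every $i>0$ we have $\Ext^i_{\T_G}(\Q,N_L)=0$.
\end{lem}

\begin{proof}
Put $S=\HH^*(\B G)$. Its generators $p$ satisfy $\sum(\deg p-1)=\dim G$. Self-duality of the Koszul complex and \eqref{eq:EM} give
\[
\RHom_S(\Q,\HH^*(\B Z_L))\cong\bigl(\Q\otimes^{\mathbb L}_S\HH^*(\B Z_L)\bigr)[\dim G]\cong R\Gamma(G/Z_L,\Q)[\dim G].
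\]
The space $G/Z_L$ has the homotopy type of a closed manifold of dimension $\dim G-d_L$. So this complex has cohomology in degrees $\leq-d_L$. The remaining factor $B(L)\otimes\HH^*(Z_L^3)[2d_L]$ in \eqref{eq:N} lies in degrees $\leq d_L$. Hence $N'=\RHom_S(\Q,N_L)$ has cohomology in degrees $\leq0$.

Write $\T_G=S\otimes\T'$, where $\T'$ is free on generators of degree $\geq1$. Then
\[
\RHom_{\T_G}(\Q,N_L)=\RHom_{\T'}(\Q,N').
\]
The Koszul resolution of $\Q$ over $\T'$ is semifree on generators of degree $\geq0$. So the right side is the limit of a tower whose layers are products of shifts $N'[j]$ with $j\geq0$. No stage has cohomology in positive degrees, and the transition maps are surjective on $\HH^0$. The limit therefore has no cohomology in positive degrees.
\end{proof}

\subsection{Step 3: Splitting}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose that (1) holds for all Levi subgroups of $G$, including $G$. Each $N_L^{W_L}$ is a direct summand of $N_L$ as a $\T_G$-module. By Lemma \ref{lem:ind} we obtain a morphism $\bigoplus_LN_L^{W_L}\to M_G$ in $D(\T_G)$. It is an isomorphism on cohomology by Theorem \ref{thm:dec}, and \eqref{eq:N} gives (2). It remains to prove (1), which we do by induction on the semisimple rank.

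\emph{The semisimple case.} Put $E=\bigoplus_{L\neq G}N_L^{W_L}$. By induction and Lemma \ref{lem:ind} there is a morphism $E\to M_G$ in $D(\T_G)$. By Theorem \ref{thm:dec} it is injective on cohomology, and its cone has cohomology $B(G)$ in degree zero.

On a minimal $A_\infty$-model of this cone, the operation with inputs $a_1,\dots,a_k\in\T_G^{>0}$ has degree $\sum\deg a_j+1-k\geq1$. So all these operations vanish, and the cone is a sum of copies of the trivial module $\Q$. We have a triangle
\[
E\longrightarrow M_G\longrightarrow B(G)\longrightarrow E[1].
\]
Its last map is zero by Lemma \ref{lem:ext}. Choose a section $\sigma\colon B(G)\to M_G$ in $D(\T_G)$.

The difference $\iota_G-\HH^0(\sigma)$ takes values in $E$. By Lemma \ref{lem:killed}, its image is annihilated by the Killing form, viewed as a class in $\HH^4(\B G)$. For $L\neq G$ this class restricts to a nonzero element of the polynomial ring $\HH^*(\B Z_L)$, over which $N_L$ is free. So the class acts injectively on $E$, and $\iota_G=\HH^0(\sigma)$.

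\emph{The general case.} Put $G_0=[G,G]$, and consider
\[
a\colon\Loc_{G_0}\times\Loc_{Z_G}\longrightarrow\Loc_G .
\]
This is a gerbe for the finite group $G_0\cap Z_G$, followed by a finite Galois cover. It comes from an isogeny, so it preserves the symplectic form and the torsion volume form; compare \cite[\S9.1]{Kau24}. Hence $a^*\varphi_G\cong\varphi_{G_0}\boxtimes\Q[2d_G]$, and the map $\varphi_G\to a_*a^*\varphi_G$ has a left inverse $\operatorname{tr}$. We obtain morphisms
\[
M_G\xrightarrow{\ a^*\ }M_{G_0}\otimes\T_{Z_G}[2d_G]\xrightarrow{\ \operatorname{tr}\ }M_G
\]
over $\T_G=\T_{G_0}\otimes\T_{Z_G}$ whose composite is the identity.

The map on good moduli spaces is finite, so $a^*$ respects the lowest perverse cohomology. It induces a $\T_{Z_G}$-linear map $N_G\to B(G_0)\otimes\T_{Z_G}[2d_G]$, and
\[
\iota_G=\operatorname{tr}\circ(\iota_{G_0}\otimes1)\circ a^* .
\]
The algebra $\T_G$ acts on both $N_G$ and $B(G_0)\otimes\T_{Z_G}$ through $\T_{Z_G}$. By the semisimple case, all three factors therefore come from morphisms in $D(\T_G)$.
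\end{proof}

\subsection{Framed Floer homology}

\begin{thm}[Framed Floer homology]\label{thm:B}
Let $K\subset G$ be a maximal compact subgroup, and put $\mathcal A=\Hom(\Z^3\times\SU(2),K)$. Then $\HP_\#^{-i}(G)\cong\HH_i(\mathcal A,\Q)$ for all $i$.
\end{thm}

\begin{proof}
Put $n_L=\dim G+2d_L$. Theorem \ref{thm:A} and \eqref{eq:EM} give
\begin{equation}\label{eq:HP}
\HP_\#^{-i}(G)\cong\bigoplus_L\bigl(B(L)\otimes\HH^{n_L-i}(Z_L^3\times G/Z_L)\bigr)^{W_L}.
\end{equation}
Here we identify $\operatorname{Tor}^{\HH^*(\B G)}(\Q,\HH^*(\B Z_L))$ with $\HH^*(G/Z_L)$. This can be done $W_L$-equivariantly, because the Eilenberg--Moore spectral sequence is natural and degenerates.

Choose each $L$ to be the complexification of $L^c=L\cap K$, and put $Z_L^c=Z_L\cap K$. Let $\mathcal A_L$ be the space of discrete parameters of $L$ which send $\Z^3\times\SU(2)$ into $L^c$. The elements $s_i$ of a discrete parameter centralise it, so they have finite order modulo $Z_L$. Hence every class in $\mathcal D(L)$ meets $\mathcal A_L$. Homomorphisms into $L^c$ which are conjugate in $L$ are conjugate in $L^c$. So the orbits of $L^c\times(Z_L^c)^3$ on $\mathcal A_L$ are indexed by $\mathcal D(L)$.

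Put $\Sigma_L=K\times_{L^c}\mathcal A_L$. Each component is the quotient of $K/Z_L^c\times(Z_L^c)^3$ by a finite subgroup of the connected group $L^c/Z_L^c\times(Z_L^c)^3$. Thus $\Sigma_L$ is a closed manifold of dimension $n_L$, and
\[
\HH^*(\Sigma_L)\cong B(L)\otimes\HH^*(Z_L^3\times G/Z_L)
\]
as representations of $W_L$. An element $w\in W_L$ acts on the orientation of $K/Z_L^c\times(Z_L^c)^3$ by $\det(w|\z(\mathfrak l))^4=1$. By Poincar\'e duality, the right side of \eqref{eq:HP} is $\bigoplus_L\HH_i(\Sigma_L/W_L)$.

Let $\rho\in\mathcal A$, and let $Z$ be a maximal torus of its centraliser in $K$. Then $\rho$ is discrete in the Levi subgroup $L=Z_G(Z)$, and $Z=Z_L^c$. Conversely, if $\rho\in\mathcal A_L$, then $Z_L^c$ is a maximal torus of its centraliser. So $\coprod_L\Sigma_L/W_L$ is the space of all such pairs $(\rho,Z)$. Its projection to $\mathcal A$ is a surjection of compact triangulable spaces. Each fibre is the space of maximal tori of a compact Lie group, which is rationally acyclic. By the Vietoris--Begle theorem, the projection is an isomorphism on rational homology.
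\end{proof}

\section{Discrete parameters and Langlands duality}\label{sec:dual}

\subsection{Fluxes}
Let $\g$ be semisimple, let $\widetilde G$ be the simply connected group with Lie algebra $\g$, and let $Z$ be its centre, written additively. The character group $Z^*$ is the corresponding centre for $\g^\vee$. Let $\mathcal P(\g)$ be the set of $\widetilde G$-conjugacy classes of quadruples $(s_1,s_2,s_3,\psi)$ in $\widetilde G$ which lift discrete parameters of the adjoint group $G_{\mathrm{ad}}$. Such a quadruple has a \emph{flux}
\[
m=([s_2,s_3],[s_3,s_1],[s_1,s_2])\in Z^3 .
\]
The group $Z^3$ acts on $\mathcal P(\g)$ by multiplying the $s_i$, and it preserves $m$. Decomposing by flux and by characters $e\in(Z^*)^3$ gives
\[
\C[\mathcal P(\g)]=\bigoplus_{m,e}B^{m,e}(\g).
\]
The $Z^3$-orbits are the elements $\rho\in\mathcal D(G_{\mathrm{ad}})$. The stabiliser $I_\rho$ consists of the triples $([g,s_1],[g,s_2],[g,s_3])$, where $g\in G_{\mathrm{ad}}$ centralises $\rho$. So $a(m,e)=\dim B^{m,e}(\g)$ is the number of $\rho$ of flux $m$ for which $e$ is trivial on $I_\rho$.

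Changing the basis of $\Z^3$ shows that $a(m,e)$ is invariant under the diagonal action of $\SL_3(\Z)$ on $(m,e)$. Taking $g=s_k$ shows that $a(m,e)=0$ unless
\begin{equation}\label{eq:iso}
e_i(m_j)=e_j(m_i)\quad\text{for all }i,j .
\end{equation}
This condition is symmetric in $m$ and $e$, and we assume it from now on.

\begin{prop}[Exchange of fluxes]\label{prop:flux}
There is an $\Out(\g)$-equivariant isomorphism $\C[\mathcal P(\g)]\cong\C[\mathcal P(\g^\vee)]$ which takes $B^{m,e}(\g)$ to $B^{e,m}(\g^\vee)$.
\end{prop}

The proof occupies the next four subsections. Both sides are tensor products over the simple factors, so we may assume that $\g$ is simple, provided we use the same isomorphism for isomorphic factors. It suffices to show that the stabiliser of $(m,e)$ in $\Out(\g)$ has the same character on $B^{m,e}(\g)$ and on $B^{e,m}(\g^\vee)$.

In types $G_2$, $F_4$ and $E_8$ the groups $Z$ and $\Out(\g)$ are trivial and $\g\cong\g^\vee$, so there is nothing to prove. In simply laced types we identify $\g^\vee$ with $\g$, and $Z^*$ with $Z$ through the discriminant pairing $b\colon Z\times Z\to\Q/\Z$. The claim is then automatic when $m=e$.

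\subsection{Type \texorpdfstring{$A$}{A}}
A discrete parameter for $\PGL_n$ is an irreducible projective representation. After a change of basis, $m=(m_1,0,0)$ with $m_1$ of some order $d$. There is exactly one parameter with this flux. It is the tensor product of the $d$-dimensional Heisenberg representation with the irreducible representation of $\SL_2$ of dimension $n/d$. Its centraliser in $\PGL_n$ is generated by $s_2$ and $s_3$. So $a(m,e)=1$ whenever \eqref{eq:iso} holds.

The outer automorphism acts by $-1$ on $Z$. If it fixes $(m,e)$, then $d\leq2$. We can then take the $s_i$ to be trivial or to lie in the quaternion subgroup of $\SL_2$. This quadruple is self-dual, so it is a fixed point in $\mathcal P(\g)$. Hence the outer automorphism acts trivially on the line $B^{m,e}$, and likewise on $B^{e,m}$.

\subsection{Types \texorpdfstring{$B$}{B} and \texorpdfstring{$C$}{C}}
We count parameters by series in $x$, giving weight $x^{\dim V}$ to a parameter with defining representation $V$. For a series $F$ we write $F'=F(x^2)$ and $F''=F(x^4)$. Put
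\[
E_\pm=\prod_{k\geq1}(1\pm x^{2k-1})=E_0\pm E_1,\qquad R=\prod_{k\geq1}(1+x^{2k}),
\]
where $E_0$ is even and $E_1$ is odd. Euler's identity gives
\begin{equation}\label{eq:euler}
E_+E_-=E_-'=R^{-1},\qquad E_+'R'=R .
\end{equation}
We also use the classical identities \cite[\S2.1]{BB}
\[
\theta_3+\theta_4=2\theta_3'',\quad\theta_3-\theta_4=2\theta_2'',\quad\theta_3^2+\theta_4^2=2(\theta_3')^2,\quad\theta_3^2-\theta_4^2=2(\theta_2')^2 .
\]
By the Jacobi triple product they read
\begin{equation}\label{eq:theta}
\begin{aligned}
E_0^2+E_1^2&=RR'(E_+'')^2,& E_0E_1&=xRR'(R'')^2,\\
E_+^4+E_-^4&=2R^2(E_+')^4,\qquad& E_+^4-E_-^4&=8xR^2(R')^4 .
\end{aligned}
\end{equation}

An orthogonal or symplectic quadruple is discrete exactly when $V$ is a sum of distinct irreducible representations of the same type as $V$. It is determined by $V$ up to conjugacy in the full isometry group. Let $S_k$ be the $k$-dimensional irreducible representation of $\SL_2$.

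In the orthogonal case, let $\mu=\{0,v\}$ be the kernel of $\operatorname{Spin}(V)\to\SO(V)$. Suppose that $g\in\SO(V)$ is an involution and that $h\in\SO(V)$ commutes with it. The commutator of their lifts, as an element of $\mu=\{\pm1\}$, is
\begin{equation}\label{eq:spin}
\det\bigl(h|\ker(g+1)\bigr),
\end{equation}
because $g$ lifts to the Clifford volume element of $\ker(g+1)$.

We write $u=(1,0,0)$ in any group $(\Z/2)^3$. Put $A=\Hom(\Z^3,\pm1)$, and let $\Pi\subset A$ be the plane of characters which are trivial on the first basis vector. Up to a change of basis, two kinds of representation occur.

\emph{(I) The $s_i$ commute on $V$.} The summands are $\chi\otimes S_k$ with $\chi\in A$. In the symplectic case $k$ is even, and each $\chi$ contributes the series $R$. In the orthogonal case $k$ is odd, and $\chi$ contributes $E_0$ or $E_1$ according to the parity of the dimension of its eigenspace.

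In the orthogonal case, consider the set of nontrivial $\chi$ whose eigenspace has odd dimension. The $s_i$ have determinant one exactly when this set sums to zero. It is then empty, or all of $A\setminus0$, or a plane without its origin, or the complement of a plane. By \eqref{eq:spin}, the flux is zero in the first two cases. It is nonzero in the other two, and equals $u$ exactly when the plane is $\Pi$. The centraliser in $\SO(V)$ changes the signs of an even number of summands. So, again by \eqref{eq:spin}, the character $u$ of $\mu^3$ is trivial on $I_\rho\cap\mu^3$ exactly when $s_1=\pm1$ on $V$.

\emph{(II) The element $s_1$ commutes with $s_2$ and $s_3$, which anticommute.} The summands are $\tau\otimes S_k$, where $\tau$ is two-dimensional and is determined by the signs $s_1$, $s_2^2$ and $s_3^2$. For each value of $s_1$, one $\tau$ is symplectic and has trivial determinant. The other three are orthogonal, and their determinants are the three nonzero elements of $\Pi$. Write $V=V_+\oplus V_-$ for the eigenspaces of $s_1$. Twisting by an element of $\Pi$ fixes $V$, and twisting by any other element of $A$ exchanges $V_+$ and $V_-$.

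\medskip
In types $B$ and $C$ we have $|Z|=2$, so by \eqref{eq:iso} we may assume that $m,e\in\{0,u\}$. In type $B$ only (I) occurs, and $s_1=-1$ is excluded. The generating series of $a(m,e)$ are
\[
\begin{aligned}
a_B(0,0)&=E_1E_0^7+E_1^7E_0,\qquad& a_B(0,u)&=E_1E_0^3,\\
a_B(u,0)&=E_1^3E_0^5+E_1^5E_0^3,& a_B(u,u)&=E_1^3E_0 .
\end{aligned}
\]
In type $C$ we compute multiplicities from the traces of elements of $A$. In (I), a nontrivial element has trace $(R')^4$. In (II), each of $V_\pm$ is counted by $F=E_+'(R')^3=R(R')^2$. Hence
\[
\begin{aligned}
a_C(0,0)&=\tfrac18\bigl(R^8+7(R')^4\bigr),\qquad& a_C(u,0)&=\tfrac12(F^2+F'),\\
a_C(0,u)&=\tfrac18\bigl(R^8-(R')^4\bigr),& a_C(u,u)&=\tfrac12(F^2-F').
\end{aligned}
\]
By \eqref{eq:euler} and \eqref{eq:theta},
\[
\begin{aligned}
a_B(0,0)+7a_B(u,0)&=\tfrac1{16}(E_+^8-E_-^8)=xR^8,\\
a_B(0,0)-a_B(u,0)&=\tfrac18(E_+^4-E_-^4)(E_+E_-)^2=x(R')^4,\\
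a_B(0,u)+a_B(u,u)&=\tfrac18(E_+^4-E_-^4)=xF^2,\\
a_B(0,u)-a_B(u,u)&=E_0E_1E_+E_-=xF' .
\end{aligned}
\]
Thus $a_B(m,e)=x\,a_C(e,m)$, as required. There are no outer automorphisms in these types.

\subsection{Type \texorpdfstring{$D$}{D}}
Here $|Z|=4$, and $b(v,z)=0$ exactly when $z\in\mu$. Let $\bar m$ and $\bar e$ be the images of $m$ and $e$ in $(Z/\mu)^3$. Then $\bar m$ records the commutators in $\SO(V)$, and $\bar e$ is the restriction of $e$ to $\mu^3$. If $\bar e=0$, then $e$ is a character of $A=(Z/\mu)^3$.

Let $\sigma$ be conjugation by a reflection. It exchanges the two elements of $Z\setminus\mu$, so it fixes $(m,e)$ only if $\bar m=\bar e=0$. In that case $B^{m,e}$ is spanned by combinations of $\SO(V)$-classes of kind (I). These have summands of odd dimension, so they are fixed by $\sigma$. Hence $\sigma$ acts trivially on $B^{m,e}$.

In type $D_4$ the other involutions in $\Out(\g)$ are conjugate to $\sigma$, and an element of order three fixes only $(0,0)$. It therefore remains to prove that $a(m,e)=a(e,m)$. There are four cases.

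\emph{Case 1: $\bar m=\bar e=0$.} Then $m,e\in\mu^3$. If both are nonzero, $(e,m)$ is in the $\SL_3(\Z)$-orbit of $(m,e)$. So we need only compare $a(0,u)$ with $a(u,0)$. The first is the multiplicity of a nontrivial character of $A$ on the classes of flux zero. The second counts $\Pi$-orbits of classes whose eigenspaces of odd dimension are indexed by $\Pi$. Thus
\[
a(0,u)=\tfrac18\bigl(E_0^8+E_1^8-(E_0')^4-(E_1')^4\bigr),\qquad
a(u,0)=\tfrac14\bigl(E_0^4E_1^4+3(E_0'E_1')^2\bigr).
\]
Eight times their difference is
\[
(E_0^4-E_1^4)^2-\tfrac12\bigl((E_+')^4+(E_-')^4\bigr).
\]
By \eqref{eq:euler} and \eqref{eq:theta}, both terms equal $(R')^2(E_+'')^4$.

\emph{Case 2: exactly one of $\bar m$ and $\bar e$ is zero.} By \eqref{eq:iso} and a change of basis, we must compare
\[
X_{i,\delta}=a\bigl((iv,0,0),(z,\delta)\bigr)\quad\text{and}\quad Y_{i,\delta}=a\bigl((z,\delta),(iv,0,0)\bigr),
\]
where $i\in\{0,1\}$, $z\in Z\setminus\mu$ and $\delta\in\mu^2$. The answers will depend only on whether $\delta$ is zero, and we write $\delta=1$ for a nonzero value.

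For $X_{i,\delta}$ we are in (I) with $s_1=\pm1$, and we twist so that $s_1=1$. The four eigenspaces then have dimensions of parity $i$, and the first coordinate of $I_\rho$ vanishes. So $X_{i,\delta}$ is the multiplicity of the character $\delta$ of $\Pi$ on these classes:
\begin{equation}\label{eq:X}
X_{i,0}=\tfrac14\bigl(E_i^4+3(E_i')^2\bigr),\qquad X_{i,1}=\tfrac14\bigl(E_i^4-(E_i')^2\bigr).
\end{equation}

For $Y_{i,\delta}$ we are in (II). The determinants of $V_+$ and $V_-$ are equal, and by \eqref{eq:spin} their common value is specified by $\delta$. So each of $V_\pm$ is counted by $F_\delta$, where
\[
F_0=R'\bigl((E_0')^3+(E_1')^3\bigr),\qquad F_1=R'E_0'E_1'E_+' .
\]
All summands have even dimension, so each $V$ gives two $\SO(V)$-classes. These are exchanged by $\sigma$, and exactly one of them has $m_1=z$. Therefore
\[
Y_{i,\delta}=\tfrac12\bigl(F_\delta^2+(-1)^iF_\delta'\bigr).
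\]
By \eqref{eq:euler} we have $F_0+3F_1=R(E_+')^2$ and $F_0-F_1=E_-'$. Together with \eqref{eq:theta}, this gives
\[
\begin{aligned}
F_0^2+3F_1^2&=E_0^4+E_1^4,\qquad& F_0^2-F_1^2&=(E_0')^2+(E_1')^2,\\
F_0'+3F_1'&=E_0^4-E_1^4,& F_0'-F_1'&=(E_0')^2-(E_1')^2 .
\end{aligned}
\]
Hence $Y_{i,0}+3Y_{i,1}=E_i^4$ and $Y_{i,0}-Y_{i,1}=(E_i')^2$. Comparison with \eqref{eq:X} shows that $Y_{i,\delta}=X_{i,\delta}$.

\emph{Case 3: $\bar m=\bar e\neq0$.} We may take both to be $u$. Then \eqref{eq:iso} gives $m_2=e_2$ and $m_3=e_3$. So $(e,m)$ is either $(m,e)$ or $\sigma(m,e)$.

\emph{Case 4: $\bar m$ and $\bar e$ are independent.} By \eqref{eq:iso} and a change of basis,
\[
m=(z_1,jv,0),\qquad e=(iv,z_2,0),
\]
where $z_1,z_2\notin\mu$ and $b(z_1,z_2)=0$. Exchanging $m$ with $e$, and then exchanging the first two basis vectors, exchanges $i$ with $j$ and $z_1$ with $z_2$.

We are in (II). The centraliser of $\rho$ is generated by the sign changes of summands, by $s_2$ and $s_3$, and, if $V_+\cong V_-$ as representations of $(s_2,s_3,\psi)$, by an involution $g$ exchanging $V_+$ and $V_-$. By \eqref{eq:iso}, $e$ is trivial on the contributions of $s_2$ and $s_3$ to $I_\rho$. By \eqref{eq:spin}, it is trivial on the contributions of the sign changes exactly when $s_2$ has determinant one on every summand. This leaves the symplectic $\tau$ and one orthogonal $\tau$. So each of $V_\pm$ is counted by $J_j=R'E_j'$.

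For the involution $g$, the commutator $[g,s_2]$ vanishes by \eqref{eq:spin}, while $[g,s_1]\notin\mu$. So $e$ is trivial on its contribution exactly when $i=0$. Hence
\[
a(m,e)=\tfrac12\bigl(J_j^2+(-1)^iJ_j'\bigr).
\]
This is symmetric in $i$ and $j$, since $J_0^2-J_1^2=R'=J_0'+J_1'$ by \eqref{eq:euler}.

\subsection{Types \texorpdfstring{$E_6$}{E6} and \texorpdfstring{$E_7$}{E7}}
Here $Z$ has prime order. Fix a generator $z$ and put $u=(z,0,0)$. The outer automorphism of $E_6$ fixes only $(0,0)$. If $m$ and $e$ are both nonzero, then \eqref{eq:iso} gives $e=\pm m$, so $(e,m)=\pm(m,e)$ is in the $\SL_3(\Z)$-orbit of $(m,e)$. It remains to show that $a(0,u)=a(u,0)$.

We use the alcove description of almost commuting elements, as in \cite{BFM}. The numbers of distinguished orbits that we need are as follows \cite{CM}.
\[
\begin{array}{c|ccccc}
\text{type}&A_n,\ B_2,\ B_3&G_2,\ C_4,\ D_4&D_6,\ E_6&F_4&E_7\\\hline
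|\Dist|&1&2&3&4&6
\end{array}
\]

Suppose that $m=(y,0,0)$ with $y\in\{0,z\}$. The centraliser $H$ of $s_1$ in $\widetilde G$ is connected and contains the whole quadruple. By discreteness it is semisimple, so $s_1$ corresponds to a vertex of the alcove.

Write $H=\widetilde H/C$ with $\widetilde H$ simply connected, and let $D$ be the centre of $\widetilde H$. The group $C$ is the root lattice of $\g$ modulo that of $\h$. The preimage of $Z$ in $D$ is the orthogonal complement $C^\perp$ for the discriminant pairing. For $c\in D$, let $\mathcal Q(\widetilde H,c)$ be the set of conjugacy classes of triples $(s_2,s_3,\psi)$ in $\widetilde H$ with finite centraliser, such that $s_2$ and $s_3$ centralise $\psi$ and $[s_2,s_3]=c$. Modulo $0\times Z\times Z$, the quadruples at our vertex form the set
\[
\mathcal R(H,y)=\coprod_{c\in C^\perp,\ c\mapsto y}\mathcal Q(\widetilde H,c)/(C^\perp)^2 .
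\]

The remaining copy of $Z$ permutes the vertices through the symmetries of the affine diagram. A free orbit of vertices contributes $|\mathcal R(H,0)|$ to $a(0,u)$ and $|\mathcal R(H,z)|$ to $a(u,0)$. At a fixed vertex, $Z$ acts through diagram automorphisms of $H$. Such a vertex contributes the number of free $Z$-orbits in $\mathcal R(H,0)$ to $a(0,u)$, and the number of all $Z$-orbits in $\mathcal R(H,z)$ to $a(u,0)$. We claim that the contributions are as follows, where a star marks a fixed vertex.
\[
\begin{array}{c|ccc|ccccc}
H&E_6&A_5A_1&(A_2^3)^*&E_7&D_6A_1&A_5A_2&(A_3^2A_1)^*&A_7^*\\\hline
\text{generator of }C&0&(3,1)&(1,1,1)&0&(\omega_+,1)&(2,1)&(1,1,1)&4\\
a(0,u)&10&5&0&30&39&11&0&0\\
a(u,0)&9&5&1&28&32&11&5&4
\end{array}
\]
Here $\omega_\pm$ are the two half-spin classes of $D_6$. The last two rows both sum to $15$ for $E_6$ and to $80$ for $E_7$. So it suffices to verify the entries.

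\emph{Vertices of type $A$.} By the type $A$ description, $\mathcal Q(\widetilde H,c)$ is a single $D^2$-orbit with stabiliser $D_c^2$. Here $D_c$ is generated by the components of $c$ in the simple factors. So $c$ contributes $|D/(C^\perp+D_c)|^2$ elements to $\mathcal R(H,y)$. For both values of $y$ this gives $4+1$ for $A_5A_1$ and $9+1+1$ for $A_5A_2$.

At the three fixed vertices, $Z$ acts trivially on $C$ and on $D/C^\perp$. For $c\in C$ it also fixes a point of $\mathcal Q(\widetilde H,c)$: take equal triples in the permuted factors, or a self-dual triple in $A_7$. So $Z$ acts trivially on $\mathcal R(H,0)$, which gives the three zeros.

On the elements $c$ over $z$, the group $Z$ acts freely. For $A_2^3$ there is one orbit, that of $(0,1,2)$, and it contributes $1$. For $A_3^2A_1$ there are the orbits of $(1,3,0)$ and $(2,0,1)$, and they contribute $1+4$. For $A_7$ there is the orbit $\{\pm2\}$, and it contributes $4$.

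\emph{The vertex $D_6A_1$.} The elements of $C^\perp$ over $z$ are $(\omega_-,0)$ and $(v,1)$. Write $\mathcal Q(c)=\mathcal Q(\operatorname{Spin}_{12},c)$, and let $D_0$ be the centre of $\operatorname{Spin}_{12}$. Then
\[
\begin{aligned}
|\mathcal R(H,0)|&=|\mathcal Q(0)/\langle\omega_-\rangle^2|+|\mathcal Q(\omega_+)/D_0^2|,\\
|\mathcal R(H,z)|&=|\mathcal Q(\omega_-)/\langle\omega_-\rangle^2|+|\mathcal Q(v)/D_0^2| .
\end{aligned}
\]
We apply (I) and (II) with $s_1=1$ and take coefficients of $x^{12}$, using
\[
E_0=1+x^4+x^6+2x^8+2x^{10}+3x^{12}+\cdots,\qquad E_1=x+x^3+x^5+x^7+2x^9+\cdots .
\]
The numbers of $D_0^2$-orbits on $\mathcal Q(0)$, $\mathcal Q(v)$ and $\mathcal Q(\omega_\pm)$ are the coefficients in $X_{0,0}$, $X_{1,0}$ and $F_0$. These are $13$, $12$ and $8$.

The number of $\langle\omega_-\rangle^2$-orbits is the sum of the multiplicities of the four characters in $\langle\omega_+\rangle^2$. The three nontrivial ones have equal multiplicities, by a change of basis in $\Z^2$. On $\mathcal Q(0)$, the character $(\omega_+,0)$ is trivial on a stabiliser exactly when $s_2=\pm1$ on $V$. Its multiplicity is the coefficient in $\frac12(E_0^2+E_0')$, which is $6$. On $\mathcal Q(\omega_-)$, it is trivial on a stabiliser exactly when $s_2$ has determinant one on every summand. Its multiplicity is the coefficient in $J_0$, which is $4$. The two entries are therefore
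\[
(13+3\cdot6)+8=39,\qquad(8+3\cdot4)+12=32 .
\]

\emph{The vertex $H=\widetilde G$ with $y=0$.} Now $s_2$ is itself a vertex, and we use the notation $H$, $C$, $D$ for its centraliser. Modulo $Z$, the pairs $(s_3,\psi)$ are the $C^\perp$-orbits of pairs consisting of a vertex of the alcove of $\widetilde H$ and a distinguished orbit of the centraliser of that vertex.

For $H$ of type $A$ these orbits form the set $D/C^\perp$, of order $|C|$. At a fixed vertex, $Z$ acts trivially on this set. For $H=E_6$ there are $3+1+1=5$ orbits, and for $H=E_7$ there are $6+3+1+1+1=12$. For $H=D_6A_1$ we take the alcove of $D_6$ modulo $\omega_-$. Its vertex orbits have types $D_6$, $D_6$, $D_4A_1^2$ and $A_3^2$, which gives $3+3+2+1=9$. The totals are
\[
5+2+3=10\ \text{ for }E_6,\qquad12+9+3+4+2=30\ \text{ for }E_7 .
\]

\emph{The vertex $H=\widetilde G$ with $y=z$.} The group $Z^2$ acts trivially on $\mathcal Q(\widetilde G,z)$, since its action is realised by conjugation by $s_2$ and $s_3$. The element $s_2$ is conjugate to $zs_2$, so it corresponds to a point of the alcove fixed by $z$. Let $H$ now be its centraliser. Then $s_3\in wH$, where $w$ normalises the maximal torus and induces the symmetry of the affine diagram. Discreteness forces $\z(\h)^w=0$. So $s_2$ is the barycentre of a $Z$-orbit of vertices, and the diagram of $H$ is obtained by deleting that orbit.

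Let $\operatorname{pr}$ be the projection of the Cartan subalgebra onto its $w$-invariants. Let $Q^\vee$ and $Q_H^\vee$ be the coroot lattices of $\widetilde G$ and $H$. By the theory of twisted conjugacy \cite{Moh}, the $H$-classes of compact elements of $wH$ are the points of the twisted alcove of $(H,w)$ modulo
\[
\Omega=\operatorname{pr}(Q^\vee)/\operatorname{pr}(Q_H^\vee).
\]
The classes with semisimple fixed algebra are the vertices, and the fixed algebras are read from the twisted affine diagrams \cite[Chapter 8]{Kac}.

The projected affine simple coroots generate $\operatorname{pr}(Q^\vee)$ with a single relation. Its coefficients are $(1,2,1)$ for $E_6$ and $(1,2,3,2,1)$ for $E_7$. So $\Omega$ is cyclic, and its order is the coefficient of the deleted orbit. If $\Omega$ is nontrivial, it acts faithfully by rotations on the type $A$ factor containing the affine node. It therefore acts freely on the vertices. We obtain the following counts of classes $(s_3,\psi)$.
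\[
\begin{array}{c|c|c|l|c}
\g&\h_{\mathrm{ss}}&|\Omega|&\text{fixed algebras at the vertices}&\text{count}\\\hline
E_6&D_4&1&G_2,\ A_1^2,\ A_2&4\\
&A_1^4&2&A_1^2\ (4\text{ times})&2\\
&A_2^3&1&A_2\ (3\text{ times})&3\\\hline
E_7&E_6&1&F_4,\ B_3A_1,\ A_2^2,\ A_3A_1,\ C_4&9\\
&A_1^2D_4&2&A_1B_3,\ A_1^2B_2\ (4\text{ times each})&4\\
&A_2^3&3&A_2^2\ (9\text{ times})&3\\
&A_3^2A_1&2&A_3A_1\ (8\text{ times})&4\\
&A_7&1&C_4,\ C_4,\ B_2A_1^2,\ A_3A_1,\ D_4&8
\end{array}
\]
The totals are $9$ and $28$. This verifies the last entries and completes the proof of Proposition \ref{prop:flux}.\qed

\subsection{Proof of Langlands duality}

\begin{thm}[Langlands duality]\label{thm:C}
Let $G$ be connected and reductive. Identify $\T_G$ with $\T_{G^\vee}$ by a Weyl-invariant inner product on the rational cocharacters. Then $M_G\cong M_{G^\vee}$ in $D(\T_G)$, and $\HP^i_\#(G)\cong\HP^i_\#(G^\vee)$ for all $i$.
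\end{thm}

\begin{proof}
Conjugacy classes of Levi subgroups correspond by $L\mapsto L^\vee$, and $W_L=W_{L^\vee}$. The inner product identifies the rational cocharacters of $Z_L$ with those of $Z_{L^\vee}$, because both are the invariants of the Weyl group of $L$. So $\T_{Z_L}\cong\T_{Z_{L^\vee}}$ as $\T_G$-algebras with an action of $W_L$. By Theorem \ref{thm:A}, it suffices to show that $B(L)\cong B(L^\vee)$ as representations of $W_L$. We may check this over $\C$.

Let $\widetilde L$ be the simply connected cover of $[L,L]$, with centre $Z$. Write $[L,L]=\widetilde L/Z_1$ and $L/Z_L=\widetilde L/Z_2$, so that $Z_1\subset Z_2\subset Z$. Then $\mathcal D(L)$ is the set of elements of $\mathcal P(\mathfrak l_{\mathrm{ss}})$ with flux in $Z_1^3$, modulo $Z_2^3$. Hence
\[
B(L)\otimes\C=\bigoplus_{m\in Z_1^3,\ e\in(Z_2^\perp)^3}B^{m,e}(\mathfrak l_{\mathrm{ss}}).
\]

Modulo the coroot lattice, $Z_1$ is the intersection of the cocharacter lattice of $L$ with the span of the coroots, and $Z_2$ is its projection to that span. Passing to dual lattices exchanges intersection and projection. So the corresponding pair of subgroups for $L^\vee$ is $Z_2^\perp\subset Z_1^\perp\subset Z^*$. The group $W_L$ acts on both sides through the same automorphisms of the Dynkin diagram of $L$. Proposition \ref{prop:flux} now gives $B(L)\otimes\C\cong B(L^\vee)\otimes\C$.

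The statement about $\HP_\#$ follows from \eqref{eq:EM}.
\end{proof}

\begin{remark}[Integer coefficients]\label{rem:Z}
The isomorphism $M_G\cong M_{G^\vee}$ fails with coefficients in $\mathbb F_2$, and hence with coefficients in $\Z$. For $\SL_2$, the cohomology is a finitely generated module over $\HH^*(\B\SL_2,\mathbb F_2)=\mathbb F_2[c_2]$, so its Betti numbers are bounded. The stack $\Loc_{\PGL_2}$ has components isomorphic to $\B(\Z/2)^2$, whose mod $2$ Betti numbers are unbounded.
\end{remark}

\end{document}
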